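# Mobility Edge for Lévy Band Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lévy band operators are random operators on $\mathbb Z^d$ with $N$ orbitals at each lattice point, $\alpha$-stable hopping between orbitals at equal or adjacent points, and a Cauchy potential of width $\delta>0$. They are finite-dimensional counterparts of Lévy matrices, whose mobility edge for $\alpha<1$ is governed by an explicit function $\lambda$. We extend $\lambda$ to the upper half plane. For a compact interval $I$ and every sufficiently large fixed $N$, we prove the following in infinite volume.

1. If $d\ge3$ and $\lambda(E+\mathrm i\delta)>1$ on $I$, then the spectrum in $I$ is purely absolutely continuous.
2. If $d\ge1$ and $\lambda(E+\mathrm i\delta)<1$ on $I$, then the spectrum in $I$ is pure point, with exponentially decaying eigenfunctions.

Thus a finite-range ergodic operator on $\mathbb Z^3$ has an Anderson transition whose location is, as $N$ tends to infinity, given by an explicit equation. As $\delta$ tends to zero, this becomes the mobility edge equation for Lévy matrices.

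# Chapter 1. Results and Preliminaries

## 1. Introduction

### 1.1. Background

A disordered quantum system in three dimensions is expected to have a *mobility edge*, an energy that separates absolutely continuous spectrum from pure point spectrum. The usual way to compute it is the self-consistent theory of [ATA73], which replaces the lattice by a tree. The scaling theory of [AALR79] suggests that this replacement is accurate in dimensions $d\ge3$ when each site is coupled to many others.

For Lévy matrices, the computation on the tree can be done in closed form [CB94, TBT16]. Aggarwal, Bordenave, and Lopatto [ABL22] made it rigorous. They proved delocalization where an explicit function $\lambda(E)$ exceeds one, and localization on the unbounded components of $\{\lambda<1\}$. Both statements concern boundary values of the resolvent on the limiting tree and averaged participation ratios.

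Lévy matrices have no spatial structure, so this leaves open whether $\lambda$ describes any finite-dimensional system. Absolutely continuous spectrum for the Anderson model on $\mathbb Z^d$ was obtained only recently [OAI26], at weak disorder and away from the transition. Here we determine both phases of a model on $\mathbb Z^d$, up to a window around the transition that closes as the number of orbitals grows.

### 1.2. Results and Proof Ideas

Our main result is Theorem 2.3. It states that the sign of $\lambda-1$ decides the spectral type of the Lévy band operator in dimensions $d\ge3$. Its two halves have separate proofs.

#### 1.2.1. Delocalization

Averaging over a Cauchy potential replaces it by $-\mathrm i\delta$ [Llo69]. We make this replacement on a set $P$ of sites, called *ports*, and study the unitary scattering matrix $S$ between them. Restoring the true potential at a port *closes* it with a uniformly random phase. Absolutely continuous spectrum follows if the diagonal entries of $S$ stay away from the unit circle as the density $p$ of ports tends to zero.

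We regard $|S_{xy}|^2$ as the conductances of an electrical network. On average, closing a port performs the classical star–mesh transformation. This gives a diffusive upper bound, so $S$ depends mostly on the disorder within distance $p^{-1/2}$. A region of that size contains $Np^{1-d/2}$ ports, and this number diverges when $d\ge3$. We then propagate two properties as $p$ decreases.

1. *Connectivity.* If $S$ has small entries, then the network evolves classically up to a small mean error (Section 7). A percolation argument prevents these errors from accumulating along surfaces (Section 8).
2. *Small entries.* In a well connected network, entropy production forces most of the conductance onto very small entries (Section 9). Closing a few selected ports early removes the rest (Section 6).

Only bounds on expectations are carried between scales. This allows the induction to start from qualitative information on the tree, which is available whenever $\lambda>1$ (Section 10).

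#### 1.2.2. Localization

We expand the resolvent in self-avoiding paths. With a harmonic weight, one step of a path contracts whenever $\lambda<1$ and the remaining sites are typical in a suitable sense (Section 11). A high-moment bound shows that typicality persists, with overwhelming probability, to spectral resolutions finer than the level spacing of a box. A finite-volume criterion then gives exponential decay (Section 12).

### 1.3. Notation

We write $\mathbb H$ for the upper half plane, $x_+=\max(x,0)$, and $\|\cdot\|_1$ for the trace norm. Constants $c,C>0$ may depend on $d,\alpha,\delta$, and the interval $I$, and may change between lines. They do not depend on $N$, on $E\in I$, or on the volume, unless we say so. For finite sets we define the *minority* $\mu(A;U)=\min(|U\cap A|,|U\setminus A|)$.

## 2. Results

### 2.1. Lévy Band Operators

**Definition 2.1.** Fix $d,N\ge1$, $\alpha\in(0,1)$, and $\delta>0$, and set $N_*=3^dN$. A *site* is an element of $\mathbb Z^d\times\{1,\dots,N\}$. The *block* $j\in\mathbb Z^d$ consists of the $N$ sites over $j$, and $|x-y|$ is the $\ell^\infty$ distance between the blocks of $x$ and $y$.

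Let $X$ be symmetric $\alpha$-stable with $\mathbb P(|X|>t)\sim t^{-\alpha}$. Let $T$ be the symmetric matrix whose entries $T_{xy}$, for $x\ne y$ and $|x-y|\le1$, are independent copies of $N_*^{-1/\alpha}X$ up to symmetry. Its other entries vanish. Let $V$ be an independent diagonal matrix whose entries are independent with density $\delta/(\pi(v^2+\delta^2))$. The *Lévy band operator* is $H=T+V$.

This operator is almost surely essentially self-adjoint on finitely supported vectors. Indeed, inside a cube of side $\ell$, an element of $\ker(H^*\pm\mathrm i)$ is determined by $O(N\ell^{d-1})$ boundary values. The projection onto this kernel therefore has zero trace per unit volume, and it vanishes by stationarity.

### 2.2. The Phase Diagram

For $z\in\mathbb H$, let $R(z)$ be the resolvent entry at the root of the Poisson weighted infinite tree [BCC11]. It satisfies

$$R\overset{d}{=}-\Big(z+\sum_j\xi_jR_j\Big)^{-1},\tag{2.1}$$

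where $(\xi_j)$ is a Poisson process of intensity $\frac\alpha2\xi^{-1-\alpha/2}d\xi$ and the $R_j$ are independent copies of $R$. The function $y(z)=\mathbb E[(-\mathrm iR(z))^{\alpha/2}]$ solves

$$y=\frac1{\Gamma(\alpha/2)}\int_0^\infty t^{\alpha/2-1}\exp\big(\mathrm itz-\Gamma(1-\tfrac\alpha2)t^{\alpha/2}y\big)\,dt$$

and extends continuously to $\overline{\mathbb H}$; see [ABL22, Section 2.2]. Write $y(z)=(-\mathrm i)^{\alpha/2}a+\mathrm i^{\alpha/2}b$. Then $a,b\ge0$, and (2.1) shows that they do not both vanish.

**Definition 2.2.** For $z=E+\mathrm i\delta\in\overline{\mathbb H}$, set

$$X_z=E+\delta\mathsf C+a^{2/\alpha}S_1-b^{2/\alpha}S_2,\qquad W_\pm=\mathbb E\big[|X_z|^{-\alpha};\ \mp X_z>0\big].$$

Here $\mathsf C,S_1,S_2$ are independent, $\mathsf C$ is standard Cauchy, and $\mathbb Ee^{-tS_i}=\exp(-\Gamma(1-\frac\alpha2)t^{\alpha/2})$. With the beta values $B_0=B(\frac{1-\alpha}2,\frac{1-\alpha}2)$ and $B_1=B(\frac{1-\alpha}2,\alpha)$, let $\lambda(z)$ be the larger eigenvalue of

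$$\frac\alpha2\begin{pmatrix}B_0W_+&B_1(W_++W_-)\\ B_1(W_++W_-)&B_0W_-\end{pmatrix}.\tag{2.2}$$

The function $\lambda$ is continuous on $\overline{\mathbb H}$. On $\mathbb R$ it equals the function $\lambda(E,\alpha)$ of [ABL22]. To see this, use the formulas for $\ell(E)$ in [ABL22, Section 11.3] and Euler's reflection formula. They show that the trace and determinant of (2.2) are the coefficients of the quadratic defining $\lambda(E,\alpha)$.

**Theorem 2.3.** Fix $d\ge1$, $\alpha\in(0,1)$, $\delta>0$, and a compact interval $I$. There exists $N_0$ such that, for every $N\ge N_0$, the following hold almost surely.

1. If $d\ge3$ and $\lambda(E+\mathrm i\delta)>1$ for all $E\in I$, then $H$ has purely absolutely continuous spectrum in $I$. The spectral measure of every site has positive density almost everywhere on $I$.
2. If $\lambda(E+\mathrm i\delta)<1$ for all $E\in I$, then $H$ has pure point spectrum in $I$, with exponentially decaying eigenfunctions.

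For $\alpha$ sufficiently near $0$ or $1$, it is shown in [ABL22] that there is a number $E_{\rm mob}(\alpha)$ with $\lambda(E)>1$ for $|E|<E_{\rm mob}$ and $\lambda(E)<1$ for $|E|>E_{\rm mob}$. Continuity of $\lambda$ then gives the following.

**Corollary 2.4.** Let $d\ge3$, let $\alpha$ be sufficiently near $0$ or $1$, and let $\varepsilon>0$. If $\delta>0$ is sufficiently small and $N\ge N_0(\delta,\varepsilon)$, then almost surely $H$ has purely absolutely continuous spectrum in $\{|E|\le E_{\rm mob}-\varepsilon\}$ and is exponentially localized in $\{E_{\rm mob}+\varepsilon\le|E|\le\varepsilon^{-1}\}$.

**Remark 2.5.** At fixed $N$, we make no claim in the remaining window around $\{\lambda=1\}$. We also do not address whether $\lambda=1$ has a unique positive root for general $(\alpha,\delta)$. The potential may be arbitrarily weak, but the proof uses that it is Cauchy.

### 2.3. Relation to Previous Work

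Mobility edges have been established on the Poisson weighted infinite tree [ABL22], on regular trees of large degree [AL25], building on [AW13], and on random regular graphs [LL26]. Theorem 2.3 concerns an operator on $\mathbb Z^d$, identifies its spectral type on both sides, and covers every component of $\{\lambda<1\}$. For Gaussian orbital models, localization at weak hopping is proved in [PSSS19], and delocalization in volumes polynomial in the band width in [DYYY25]. Extreme eigenvectors of heavy-tailed band matrices are studied in [BP14].

The closest work on delocalization is [OAI26], which proves purely absolutely continuous spectrum on an interval for the Anderson model with weak uniform disorder in $d\ge3$. It also trades artificial damping for true randomness. It uses the Laplacian formed from squared resolvent entries, fourth-power bounds, and a unitary scattering matrix. Its induction starts from the free operator, and it does not locate a mobility edge. We use no result from it.

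Several of our tools come from elsewhere:

- the relation between Cauchy variables and uniform scattering phases [Bro95];
- the view of random elimination as a martingale of Laplacians [KS16];
- the double-well argument of [MM77];
- expander pruning, as in [SW19];
- entropy increments for random walks [KV83];
- tree-graph bounds [AN84];
- the fractional moment method and its finite-volume criteria [AM93, ASFH01].

The rank-two structure behind (2.2) is from [TBT16, ABL22].

## 3. Proof Outline

We introduce ports in Section 3.1 and state there the two propositions that the later chapters prove. Section 3.2 deduces Theorem 2.3 from them.

### 3.1. Ports and the Main Estimates

Replace $\mathbb Z^d$ by the torus $(\mathbb Z/L\mathbb Z)^d$. Outside Chapter 3, $L$ is a power of two that is taken large after all other parameters.

For a set $P$ of sites, let $H_P$ be obtained from $H$ by replacing $V_x$ with $-\mathrm i\delta$ for each $x\in P$. The *scattering matrix* $S$ of $P$ is the restriction to $P$ of

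$$1+2\mathrm i\delta(H_P-E-\mathrm i\eta)^{-1}.$$

By the resolvent identity it is a symmetric contraction, and it is unitary if $\eta=0$. In that case the inverse exists almost surely, since $E$ is almost surely not an eigenvalue of any principal submatrix of $H$. We take $\eta=0$ unless stated otherwise. Set

$$K_{xy}=|S_{xy}|^2\mathbf 1_{x\ne y},\qquad m_x=1-|S_{xx}|^2,\qquad K(A,A')=\sum_{x\in A,\,y\in A'}K_{xy}.$$

A *Bernoulli set* of density $p$ contains each site independently with probability $p$.

**Proposition 3.1.** Under the assumptions of Theorem 2.3(1), there exist $c>0$ and $N_0$ with the following property. If $N\ge N_0$, $E\in I$, and $P$ is a Bernoulli set of any density $p>0$, then $\mathbb E[m_x\mid x\in P]\ge c$ for all large $L$.

**Proposition 3.2.** Under the assumptions of Theorem 2.3(2), for each large $N$ there exist $t,c_N,C_N>0$ such that, on $\mathbb Z^d$,

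$$\mathbb E\big|(H-E-\mathrm i\eta)^{-1}_{xy}\big|^t\le C_Ne^{-c_N|x-y|}\qquad\text{for }E\in I,\ 0<\eta\le N^{-3/2}.$$

These are proved in Sections 10.4 and 12.3, respectively.

### 3.2. Conclusion

*Proof of Theorem 2.3(1).* By Lemma 5.1(3) below, taking $\eta>0$ changes $\mathbb E[m_x\mid x\in P]$ by at most $C\eta/p$. For fixed $\eta>0$ we may let $L\to\infty$. So this expectation is at least $c-C\eta/p$ on $\mathbb Z^d$.

Fix $x$, and write $(H-z)^{-1}_{xx}=(V_x-w(z))^{-1}$, where $w$ does not depend on $V_x$. The scattering matrix of $\{x\}$ is $s(z)=(w-\mathrm i\delta)/(w+\mathrm i\delta)$. Couple the Bernoulli sets monotonically in $p$, and add $x$ to each. Let $\mathcal F_p$ be generated by $T$, the coupling, and the potentials outside $P$. By (F1) below, $S_{xx}=\mathbb E[s(E+\mathrm i\eta)\mid\mathcal F_p]$.

For almost every $E$, the limit $s=s(E+\mathrm i0)$ exists almost surely. Letting $\eta\to0$ gives $\mathbb E|\mathbb E[s\mid\mathcal F_p]|^2\le1-c$. Letting $p\to0$, martingale convergence gives $\mathbb E|s|^2\le1-c$. Hence $\operatorname{Im}w(E+\mathrm i0)>0$ with positive probability. By ergodicity and Fubini's theorem, almost surely, at almost every $E\in I$ some site has positive spectral density.

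We now use [JL00, Theorem 1.1]. It states that if two orthonormal vectors carry independent absolutely continuous potentials, and their cyclic subspaces are almost surely not orthogonal, then their spectral measures are almost surely equivalent. This applies to any two sites with $T_{xy}\ne0$. So every site has positive spectral density almost everywhere on $I$.

Finally, the singular part of the spectral measure of $x$ in $I$ is carried by the set where $w(E+\mathrm i0)$ does not exist in $\mathbb H$. This set is Lebesgue null and independent of $V_x$. Spectral averaging shows that it carries no mass. ∎

*Proof of Theorem 2.3(2).* By Proposition 3.2 and Fatou's lemma, for almost every $E\in I$ each column of the resolvent almost surely stays bounded in $\ell^2$ as $\eta\to0$, and its limit decays exponentially. The Simon–Wolff criterion [SW86] converts this into pure point spectrum with exponentially decaying eigenfunctions, as in [AM93]. ∎

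## 4. Miscellaneous Preliminaries

### 4.1. Standard Facts

We use the following known facts.

**(F1)** If $F$ is bounded and holomorphic in the lower half plane, with boundary values $F(v)$, then $\mathbb EF(V_x)=F(-\mathrm i\delta)$. Applying this to $(-\mathrm i(w-v))^{-t}$ gives $\mathbb E|w-V_x|^{-t}\le C_t|w+\mathrm i\delta|^{-t}$ for $w\in\mathbb H$ and $0<t<1$.

**(F2)** For $0<t<1$, every resolvent entry $G_{xy}$ satisfies $\mathbb E|G_{xy}|^t\le C_t$, where only $V_x,V_y$ are integrated. In finite volume, the mean number of eigenvalues in an interval is at most $C$ times its length times the number of sites. See [AW15].

**(F3)** Changing one row and the matching column of $H$ changes a resolvent or scattering matrix by rank at most two.

**(F4)** As $N\to\infty$, the weighted graph $T$ seen from one site, or from two, converges to one, or two independent, Poisson weighted infinite trees. For fixed $\eta>0$ the corresponding resolvent columns converge in $\ell^2$ [BCC11, Section 2]. Independent site marks, such as potentials and membership in a Bernoulli set, are carried along by this convergence. The blocks become a tree-indexed random walk with uniform steps in $\{-1,0,1\}^d$. Since this holds along any sequence of parameters, it is uniform in large $L$, in $E\in I$, and in $p$ bounded below.

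### 4.2. The Transfer Kernel

For $\sigma\in\{+,-\}$ and $u>0$, define

$$k_{\sigma\sigma}(u)=\tfrac\alpha2W_\sigma u^{-\alpha/2}(1+u)^{\alpha-1},\qquad k_{\sigma,-\sigma}(u)=\tfrac\alpha2\big(W_\sigma\mathbf 1_{u<1}+W_{-\sigma}\mathbf 1_{u>1}\big)u^{-\alpha/2}|1-u|^{\alpha-1}.$$

For $s\in(\alpha,1]$, let $\mathsf M_s$ be the $2\times2$ matrix $\int_0^\infty u^{s/2}k(u)\,du/u$.

**Lemma 4.1.** The matrix $\mathsf M_1$ equals (2.2), and $u^{1/2}k_{\sigma\sigma'}(u)=u^{-1/2}k_{\sigma'\sigma}(1/u)$. Moreover, for $F\ge0$ and $Y=X_z+\sigma'w$,

$$\frac\alpha2\int_0^\infty\mathbb E\Big[|Y|^{-\alpha/2}F\Big(\frac w{|Y|}\Big);\ \sigma Y<0\Big]\frac{dw}{w^{1+\alpha/2}}=\int_0^\infty F(u)k_{\sigma\sigma'}(u)\frac{du}u.\tag{4.1}$$

*Proof.* The first claim consists of beta integrals, and the second follows by inspection. For (4.1), set $w=|X_z|v$, which produces a factor $|X_z|^{-\alpha}$. If $X_z$ has sign $\sigma'$, substitute $u=v/(1+v)$. Otherwise substitute $u=v/|1-v|$, separately on $v<1$ and $v>1$. ∎

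# Chapter 2. Delocalization

Throughout this chapter, $d\ge3$ and $E\in I$.

## 5. Scattering Matrices

Section 5.1 describes the effect of closing one port. Section 5.2 uses this to approximate $S$ by a local function of the disorder.

### 5.1. Closing a Port

To *close* $u\in P$ is to remove it from $P$. By the rank-one resolvent formula, the new scattering matrix is

$$S'_{xy}=S_{xy}+\tau\psi_x\psi_y,\qquad \psi_x=S_{ux}\ (x\ne u),\qquad \tau=\frac{\zeta}{1-\zeta S_{uu}},\qquad \zeta=\frac{V_u+\mathrm i\delta}{V_u-\mathrm i\delta}.\tag{5.1}$$

We apply (5.1) to any symmetric contraction. It preserves this class, and it commutes with restriction to a subset containing $u$. The phase $\zeta$ is uniform, so

$$\mathbb E\tau=0,\qquad \mathbb E|\tau|^2=1/m_u,\qquad |\tau|\le2/m_u,\qquad \|\psi\|^2\le m_u.\tag{5.2}$$

The last bound is an equality when $S$ is unitary.

A *procedure* closes ports one at a time. Each choice may depend on $T$, on auxiliary independent randomness, and on the potentials of sites that are already closed. Thus each new phase is uniform given the past, and the entries of $S$ are martingales. Given $P$, we call an object *prescribed* if it depends only on $T$, the auxiliary randomness, and the potentials outside $P$.

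For a real function $f$ on $P$, set

$$e_x(f)=\sum_yK_{xy}(f_x-f_y)^2,\qquad\mathcal E(f)=\frac12\sum_xe_x(f).$$

**Lemma 5.1.** Close the port $u$, and mark the new quantities by primes. In the first two statements, $S$ is unitary.

1. Let $f:P\setminus\{u\}\to[-1,1]$, and extend it to $u$ so as to minimize $\mathcal E(f)$. Then $\mathcal E'(f)=\mathcal E(f)+\xi_u(f)$, where $\mathbb E\xi_u(f)=0$ and $|\xi_u(f)|\le C$. There is a variable $X_u$ with $\mathbb EX_u^2\le C$ such that, for all such $f$ and $g$,
$$|\xi_u(f)-\xi_u(g)|^2\le X_u^2\sum_xK_{ux}(f_x-g_x)^2.$$
2. For fixed $f$, the energy $\mathcal E(f)$ is a supermartingale under any procedure.
3. If two symmetric contractions $S,\tilde S$ undergo the same closings, then $\|S-\tilde S\|_1$ is a supermartingale.

*Proof.* Let $v(f)=\min_c\sum_xK_{ux}(f_x-c)^2\le m_u$. Expanding the square in (5.1) gives

$$\xi_u(f)=(m_u|\tau|^2-1)v(f)+\operatorname{Re}\Big(\tau\sum_{x,y}\bar S_{xy}\psi_x\psi_y(f_x-f_y)^2\Big).$$

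Now use (5.2) and $\|S\|\le1$, and take $X_u=C(1+|\tau|)m_u^{1/2}$. This proves (1), and (2) follows.

The differential of (5.1) sends $vw^{\mathsf T}$ to $(Jv)(Jw)^{\mathsf T}$, where $(Jv)_x=v_x+\tau v_u\psi_x$. By (5.2), $\mathbb E\|Jv\|^2\le\|v\|^2$. Apply this to a singular value decomposition of $S-\tilde S$, and integrate along the segment from $S$ to $\tilde S$. This proves (3). ∎

### 5.2. Local Approximation

Let $S^0=1+2\mathrm i\delta(T-E-\mathrm i\delta)^{-1}$ be the scattering matrix of the set of all sites.

**Lemma 5.2.** We have $\mathbb E\sum_y|S^0_{xy}|^2|x-y|^2\le C$. Further, let $Q^+$ be a cube of side $5\ell$. Let $\hat S^0$ be the conditional expectation of $S^0|_{Q^+}$ given the entries of $T$ within distance $\ell$ of $Q^+$. Then $\mathbb E\|S^0|_{Q^+}-\hat S^0\|_1\le CN$.

*Proof.* Choose a constant $t_0$ with $\mathbb P(|T_{xy}|>t_0)\le1/(2N_*)$. A *cluster* is a component of the graph of entries exceeding $t_0$. Call $x$ *heavy* if its cluster has more than $h$ sites, or if $\sum_y|T_{xy}|\mathbf 1_{|T_{xy}|\le t_0}>h$. This event depends on $T$ within distance $h+1$ of $x$. It has probability at most $Ce^{-ch}$, by subcritical branching and because $\alpha<1$.

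Set the rows of heavy sites to zero, and call the resulting matrix and resolvent $T'$ and $G'$. By (F3), the expected rank of the change is at most $Ce^{-ch}$ per site. Given a $1$-Lipschitz function $\varphi_0$, let $\varphi(x)$ be its minimum on the $T'$-cluster of $x$. Then $|\varphi-\varphi_0|\le h$, and $\|e^{u\varphi}T'e^{-u\varphi}-T'\|\le Cuh^2$ for $0\le uh\le1$. Hence

$$\|e^{u\varphi}G'e^{-u\varphi}\|\le2/\delta\qquad\text{for }u=c/h^2.$$

Take $\varphi_0$ to be the distance from a block, and $h=\lceil\ell^{1/3}\rceil$. This gives $\mathbb E\sum_{|y-x|>\ell}|S^0_{xy}|^2\le Ce^{-c\ell^{1/3}}$, which proves the first claim.

For the second, resample the distant entries of $T$. In both copies, remove only the heavy sites within distance $\ell/2$ of $Q^+$. Take $\varphi_0=\min(\operatorname{dist}(\cdot,Q^+),\ell/3)$ and $\chi=\mathbf 1_{\varphi\le\ell/6}$. The two resolvents satisfy $\chi G'-\tilde G'\chi=\tilde G'[T',\chi]G'$. The commutator has norm at most $h$ and is supported where $\varphi\ge\ell/6-2h-1$. So the mean trace norm of the difference on $Q^+$ is at most $CN\ell^de^{-c\ell^{1/3}}$. Jensen's inequality finishes the proof. ∎

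Apply Lemma 5.1(2) to the functions $L\cos(2\pi x_i/L)$ and $L\sin(2\pi x_i/L)$. For every port set produced by a procedure, we obtain the diffusive bound

$$\mathbb E\sum_{x,y\in P}K_{xy}|x-y|^2\le CNL^d.\tag{5.3}$$

A *rule of range $b$* is a procedure, attached to a block, that uses and affects only data within distance $b$ of that block. A port set $P$ is *$b$-local* if it consists of the sites closed by no member of a $b\mathbb Z^d$-invariant family of such rules. The rules may be run in any order, skipping sites that are already closed.

Let $P$ be $b$-local, and let $Q$ be a cube of side $\ell\ge b$. The rules attached within distance $b$ of $Q$ determine $P\cap Q$. They close only sites of the concentric cube $Q^+$ of side $5\ell$. Apply these closings to $\hat S^0$, restrict the result to $P\cap Q$, and extend it by zero. We call this contraction $\hat S^Q$. It is prescribed, and it depends only on data within distance $3\ell$ of $Q$.

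**Lemma 5.3.** For $1\le w\le\ell$,

$$\mathbb E\sum_{x\in P:\ \operatorname{dist}(x,Q^c)\ge w}\ \sum_{y\in P}|S_{xy}-\hat S^Q_{xy}|^2\le CN\ell^dw^{-2}.$$

This remains true after a further procedure, with $\hat S^Q$ updated by (5.1), if its closings in $Q$ can be decided without further closings outside $Q$.

*Proof.* First perform only the closings used in $\hat S^Q$, and call the resulting unitary matrix $S^1$. By Lemmas 5.1(3) and 5.2, $\mathbb E\|S^1|_Q-\hat S^Q\|_1\le CN$. This bounds the squared Hilbert–Schmidt norm as well.

All remaining closings occur outside $Q$. Entries of $S$ are martingales and rows have norm one. So for $x\in P\cap Q$,

$$\mathbb E\Big[\sum_{y\in Q}|S_{xy}-S^1_{xy}|^2+\sum_{y\notin Q}|S_{xy}|^2\ \Big|\ S^1\Big]=\sum_{y\notin Q}|S^1_{xy}|^2.$$

Summed over the relevant $x$, the right side is at most the $S^1$-energy of $\min(1,\operatorname{dist}(\cdot,Q^c)/w)$. By Lemmas 5.1(2) and 5.2, this has mean at most $CN\ell^dw^{-2}$. ∎

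## 6. Scattering Matrices With Small Entries

This section tracks a decomposition of $S$ into a nearly diagonal part and a part with small entries.

Give each site an independent rate-one exponential *clock*. A port set *at density $p$* contains only sites whose clocks have not rung by time $\log(1/p)$. We write $\mathcal N=pNL^d$, so that $\mathbb E|P|\le\mathcal N$. *Thinning for time $t$* means closing ports as their clocks ring during a further time $t$. It changes the density to $pe^{-t}$, and $\mathcal N$ to $\mathcal N_t=e^{-t}\mathcal N$.

### 6.1. The Decomposition

Let $S=B+D$ be a symmetric contraction, with $B$ and $D$ symmetric. For $\rho\in[0,\infty]$, set

$$\beta_u=\sum_{y\ne u}|B_{uy}|^2,\qquad \Phi_u=\beta_u+(|B_{uu}|-\rho)_+^2,\qquad\Phi_\rho=\sum_u\Phi_u,\qquad\Theta=\sum_{x,y}|D_{xy}|^4.$$

Fix a small $a>0$. When $u$ is closed, split $\psi=\mathsf b+\mathsf d$ as follows. If $m_u<a$, take $\mathsf d=0$. Otherwise take $\mathsf d_x=\psi_x\min(1,|D_{ux}|/|\psi_x|)$, so that $|\mathsf b_x|\le\min(|\psi_x|,|B_{ux}|)$. Set $B'=B+\tau\mathsf b\mathsf b^{\mathsf T}$ and $D'=S'-B'$.

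**Lemma 6.1.** Closing $u$ changes $\Phi_\rho$ on average by at most

$$-\Phi_u-\beta_u(1-\beta_u/m_u)_+\quad\text{if }m_u\ge a,\qquad\qquad-\Phi_u+a\quad\text{if }m_u<a.\tag{6.1}$$

If ports close at rates at most two, then $\mathbb E\Theta(t)\le e^{C_at}\,\mathbb E\Theta(0)$. Both bounds also hold if some ports are *deleted*, meaning that we take $\tau=0$.

*Proof.* Removing row and column $u$ lowers $\Phi_\rho$ by $\Phi_u+\beta_u$. The function $\Phi_\rho$ is the squared distance from $B$ to a convex set. So the centered increment $\tau\mathsf b\mathsf b^{\mathsf T}$ raises its mean by at most $\|\mathsf b\|^4/m_u$. This gives (6.1).

If $m_u<a$, then $\Theta$ does not increase. Otherwise $D_{xy}$ receives a centered increment of size at most $|\tau|(|D_{ux}||\psi_y|+|\psi_x||D_{uy}|)$. Summed over $u$, the mean increases of $\Theta$ are at most

$$C_a\sum_{u,x,y}\big(|D_{xy}|^2|D_{ux}|^2+|D_{ux}|^4\big)K_{uy}\le C_a\Theta,$$

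since the row sums of $K$ are at most one. ∎

### 6.2. Fine and Quiet Port Sets

**Definition 6.2.** Write $\mathcal I(S)=\sum_{x,y}K_{xy}^2$. Let $P$ be a port set at density $p$.

- It is *$(\rho,\beta,\theta)$-fine* if $S$ has a decomposition with $\mathbb E\Phi_\rho\le\beta\mathcal N$ and $\mathbb E\Theta\le\theta\mathcal N$. By convexity, we may take the decomposition to be a function of $S$.
- It is *$\iota$-quiet* if, whenever a prescribed subset of $P$ is closed using fresh rate-one clocks, $\mathbb E\mathcal I\le\iota\mathcal N$ at all times up to $\log(1/\iota)$.

From now on we fix $\rho_*<1$, on which constants may depend, and set $m_*=(1-\rho_*)/2$. If $P$ is $(\rho,\beta,\theta)$-fine with $\rho\le\rho_*$, then

$$\mathbb E\mathcal I(S)+\mathbb E\#\{x:m_x<m_*\}\le C(\beta+\theta)\mathcal N.\tag{6.2}$$

**Lemma 6.3.** Let $\rho<\rho'\le\rho_*$ and $t\ge0$. In the first two statements, $P$ is $(\rho,\beta,\theta)$-fine.

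1. After thinning for time $t$, the port set is $(\rho,\ e^{t/100}\beta+e^{Ct}\theta,\ e^{Ct}\theta)$-fine at density $pe^{-t}$.
2. After a prescribed subset is closed at rate one for time $t$, the port set is $(\rho,\ \beta+e^{Ct}\theta,\ e^{Ct}\theta)$-fine at density $p$. If the subset is closed completely, the same holds with $\beta+e^{-t}$ in place of $\beta$.
3. Start from any decomposed contraction, and thin it. *Flag* $u$ whenever $m_u<a$, or $\beta_u>m_u/2$, or $|B_{uu}|>\rho'$. Close or delete flagged ports at an additional rate one. Then
$$\mathbb E\Phi_{\rho'}(t)\le e^{-3t/2}\Phi_\rho(0)+e^{Ct}\Theta(0),\qquad e^t\,\mathbb E|P(t)|\ge|P(0)|-\frac{C\big(\Phi_\rho(0)+e^{Ct}\Theta(0)\big)}{(\rho'-\rho)^2}.$$

*Proof.* Suppose $a\le(1-\rho_*)/3$ and $m_u<a$. Then one of $|B_{uu}|-\rho_*$ and $|D_{uu}|$ is at least $(1-\rho_*)/3$. We may therefore fix $a$ so small that $a\mathbf 1_{m_u<a}\le\Phi_u/100+C|D_{uu}|^4$.

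Statement (1) and the first part of (2) now follow from Lemma 6.1 and Grönwall's inequality. To close the subset completely, use $\mathsf d=0$ at each port of it that remains at time $t$. Each such port costs at most one, and their mean number is at most $e^{-t}\mathcal N$.

In (3), by (6.1), every port contributes at most $-\frac32\Phi_u+C|D_{uu}|^4$ to the drift of $\Phi_{\rho'}$, where $\Phi_u$ is computed with $\rho'$. This gives the first bound. Computed with $\rho$, a flagged port has $\Phi_u+|D_{uu}|^4\ge c(\rho'-\rho)^2$. So if $F$ is the number of flagged ports, the drift of $\Phi_\rho$ is at most $-\Phi_\rho-c(\rho'-\rho)^2F+C\Theta$. This bounds $\int_0^te^s\,\mathbb EF(s)\,ds$, which equals $|P(0)|-e^t\,\mathbb E|P(t)|$. ∎

## 7. Comparison With Classical Networks

Eliminating vertices of a classical network does not change minimal energies. Here we show that the same holds for a quiet port set, up to a small additive error.

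**Lemma 7.1.** Let $P$ be $\iota$-quiet, and let $P'\subset P$ be prescribed, with scattering matrix $S'$.

1. We have $\mathbb E\sum_{x\in P'}|S'_{xx}-S_{xx}|+\mathbb E\mathcal I(S')\le C\iota^{1/5}\mathcal N$.
2. Let $\epsilon\in(0,1)$. Let $\Psi$ be the minimum of at most $2^{\iota\mathcal N}$ prescribed lower semicontinuous functions $\Psi_i:[-1,1]^{P'}\to\mathbb R\cup\{\infty\}$, none identically infinite, such that each $\Psi_i(f)+(1-\epsilon)\sum_{P'}m_xf_x^2$ is convex. Set
$$J=\min_{f\in[-1,1]^P}\big(\mathcal E(f)+\Psi(f|_{P'})\big),\qquad J'=\min_{f\in[-1,1]^{P'}}\big(\mathcal E'(f)+\Psi(f)\big).$$
Then $\mathbb E(J-J')_+\le C\epsilon^{-1}\iota^{1/11}\mathcal N$.

*Proof.* Close $P\setminus P'$ at rate one, and index all quantities by time.

The diagonal entries are martingales. Their total variance rate is at most $\sum_{u,x}K_{ux}^2/m_u\le\sum_u(\sum_xK_{ux}^2)^{1/2}$, whose mean is at most $\iota^{1/2}\mathcal N$. Hence

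$$\mathbb E\sum_x|S_{xx}(t)-S_{xx}(0)|\le C\iota^{1/5}\mathcal N\qquad\text{for }t\le\log(1/\iota).\tag{7.1}$$

After that time, on average at most $\iota\mathcal N$ closings remain. Each changes $S$ by rank one. This proves (1).

For (2), set $h=\iota^{1/10}$. We first show that $\mathbb E(J_t-J_{t+h})_+\le Ch^2\epsilon^{-1}\mathcal N$ for $t\le\log(1/h)$. Condition on the state at time $t$.

*Step 1: a net of minimizers.* The matrix $K$ has at most $\mathcal Ih^{-4}$ eigenvalues of modulus above $h^2$. Let $\Pi$ be the corresponding projection. Using a net in its range, cover the cube of functions by at most $(C/h)^{\mathcal Ih^{-4}}$ closed convex sets, on each of which $\|\Pi(f-f')\|\le h|P|^{1/2}$. On such a set, $|\langle f-f',K(f-f')\rangle|\le5h^2|P|$.

For each set and each $i$, let $f^*$ minimize $\mathcal E_t+\Psi_i$ on that set. Recall that $\mathcal E_t(f)=\sum m_x(t)f_x^2-\langle f,Kf\rangle$. Let $f$ lie in the same set, and put $g=f-f^*$. Comparing $f^*$ with the midpoint $(f+f^*)/2$ gives

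$$\mathcal E_t(f)+\Psi_i(f)\ge J_t+\frac\epsilon2\sum_xm_x(t)g_x^2-Ch^2|P|-C\sum_x|m_x(t)-m_x(0)|.\tag{7.2}$$

*Step 2: the noise on the net.* Let $f$ attain $J_{t+h}$. Extend it backwards through the ports closed during $(t,t+h]$, as in Lemma 5.1(1). For some $i$ we get $J_{t+h}=\mathcal E_t(f)+\Psi_i(f)+\sum_u\xi_u(f)$. For each $f^*$, the sum $\sum_u\xi_u(f^*)$ is a martingale with at most $|P|$ bounded increments. Azuma's inequality and a union bound give

$$\mathbb E\max_{f^*}\Big|\sum_u\xi_u(f^*)\Big|\le C\big(\iota h^{-4}\log(C/h)\big)^{1/2}\mathcal N\le Ch^2\mathcal N.$$

*Step 3: the noise off the net.* Let $w_x=\sum_uK_{ux}$, where each term is evaluated just before $u$ is closed. By Lemma 5.1(1),

$$\sum_u|\xi_u(f)-\xi_u(f^*)|\le\frac{\epsilon}{2h}\sum_xw_xg_x^2+\frac h{2\epsilon}\sum_uX_u^2.$$

The last term has mean at most $Ch^2\epsilon^{-1}\mathcal N$. The compensator of $w_x$ is at most $\int_t^{t+h}m_x(s)\,ds$, and the martingale parts have total variance at most $h\iota\mathcal N$. With (7.1), this gives $\mathbb E\sum_x(w_x-hm_x(t))_+\le Ch^3\mathcal N$. So the first term is absorbed by the quadratic term in (7.2), up to a mean error $Ch^2\mathcal N$.

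This proves the bound on one time step. Sum it up to time $\log(1/h)$. On average at most $h\mathcal N$ closings then remain, and by Lemma 5.1(1) each lowers the minimum by at most $C$. The total is at most $C\epsilon^{-1}h\log(C/h)\mathcal N$. ∎

## 8. Coarse Graining

In this section we pass a Cheeger inequality from one length scale to the next. The result is Proposition 8.2. Its proof uses a percolation estimate, given in Section 8.2. Section 8.4 explains how to discard the ports that violate the inequality.

### 8.1. Connectivity at a Scale

A *scale* is a triple $(p,r,R)$, where $r$ and $R$ are powers of two, $R$ is large, and $R\le r\sqrt p\le2R$. Tile the torus by cubes $q$ of side $r$, called *cells*. Let $q^j$ be the concentric cube of side $(2j+1)r$. Set

$$n=Npr^d,\qquad M=R^{10},\qquad k=1000d.$$

For $A\subset P$ and a cube $Q$, write $\operatorname{cut}_Q(A)=K(A\cap Q,(P\cap Q)\setminus A)$. For $U\subset P$, define

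$$\Delta_q(\gamma;U)=\max_{A\subset P}\Big(\mu(A;U\cap q^1)-\gamma^{-1}\operatorname{cut}_{q^2}(A)\Big)\ge0.$$

**Definition 8.1.** The pair $(P,U)$ is *$(\gamma,\kappa)$-connected* if

$$\mathbb E\big(\Delta_q(\gamma;U)-\kappa n\big)_+\le R^{-3/5}n,\qquad\mathbb P(|U\cap q|<n/2)\le R^{-3/5}.$$

It is *$(\gamma,\kappa)$-admissible* if the following also hold.

1. We have $R^{-1.01}\le\gamma\le R^{-1}$, $R^{-1/100}\le\kappa\le R^{-1/200}$, and $n\ge R^k$.
2. The set $P$ is at density $p$, is $r$-local, and is $R^{-k}$-quiet.
3. The set $U$ is prescribed, by a function of the data within distance $Cr$ that commutes with translations by cells.
4. We have $\mathbb E|U|\ge0.6\,\mathcal N$ and $\mathbb E\#\{x\in U:m_x<m_*\}\le R^{-k}\mathcal N$.

Here $P$ and $U$ may use the clocks only up to time $\log(1/p)$.

**Proposition 8.2.** Let $(P,U)$ be $(\gamma,\kappa)$-admissible, and let $R'\in[R,R^{1.1}]$ be a power of two. Set $\Lambda=R^4R'$. Let $P'$ be obtained by thinning $U$ for time $\log M$. Then $(P',P')$ is $(c\gamma R/R',C\kappa)$-connected at the scale $(p/M,\Lambda r,R')$.

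We record two estimates for later use. First, let $f$ take values in $[-1,1]$, and let $F_q$ be a median of $f$ on $U\cap q^1$. Integrating the definition of $\Delta_q$ over the level sets of $f$ gives

$$\sum_{x\in U\cap q^1}|f_x-F_q|\le2\Delta_q(\gamma;U)+\gamma^{-1}\sum_{x\in P\cap q^2}e_x(f)^{1/2}.\tag{8.1}$$

Second, suppose $P'$ retains each port of $U$ independently with probability $\pi$. Define the sampling error

$$\mathrm{err}_q=\sum_y\big|K(y,P'\cap q)-\pi K(y,U\cap q)\big|+\big||P'\cap q|-\pi|U\cap q|\big|+(|P\cap q|-2n)_++\#\{x\in U\cap q:m_x<m_*\}.$$

For an admissible pair,

$$\mathbb E\sum_q\mathrm{err}_q\le R^{-50}\mathcal N.\tag{8.2}$$

Indeed, in the first term, pairs $(y,q)$ within distance $R^{30}r$ contribute at most $CR^{15d-k/2}\mathcal N$, by a variance bound and Cauchy–Schwarz. The other pairs contribute at most $CR^{-60}\mathcal N$, by (5.3). The next two terms contribute at most $Cn^{-1/2}\mathcal N$, and the last is bounded by assumption.

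### 8.2. Percolation of Good Cells

Let $(P,U)$ be admissible. If $|U\cap q|<n/2$ or $|P\cap q^2|>2\cdot5^dn$, set $c_q=0$. Otherwise define $c_q\ge0$ by

$$c_q^2=\min\Big\{1,\ \min_{A:\ \mu(A;U\cap q^1)\ge4\kappa n}\frac{2\operatorname{cut}_{q^2}(A)}{\gamma\,\mu(A;U\cap q^1)}\Big\}.$$

Call $q$ *good* if $c_q>1/2$. A good cell has $\Delta_q(\gamma/8;U)\le4\kappa n$. Conversely, $c_q=1$ if the two counts are in range and $\Delta_q(\gamma;U)\le2\kappa n$. So $\mathbb P(c_q<1)\le R^{-1/2}$.

**Lemma 8.3.** Let $\mathfrak B$ be a cube of side $3\Lambda$ in the lattice of cells. With probability at least $1-R^{-0.7}$, every $\mathcal A\subset\mathfrak B$ satisfies

$$\mu(\mathcal A;\mathfrak B)\le C\kappa|\mathfrak B|+C\Lambda\cdot\#\{\text{adjacent pairs of good cells in }\mathfrak B\text{ separated by }\mathcal A\}.\tag{8.3}$$

In particular, at most $C\kappa|\mathfrak B|$ cells of $\mathfrak B$ are then not good.

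*Proof.* For an edge $e=\{q,q'\}$, set $c_e=(2\min(c_q,c_{q'})-1)_+$. Say that a cube $\mathfrak B$ of side $D$ has property $\mathsf H(C_0)$ if

$$\mu(\mathcal A;\mathfrak B)\le C_0\kappa D^d+C_0D\sum_{e\subset\mathfrak B,\ e\in\partial\mathcal A}c_e^2\qquad\text{for all }\mathcal A.$$

Choose sides $6=D_0<\dots<D_J=3\Lambda$ whose ratios are powers of two in $[R^{0.05},R^{0.11}]$. Then $40\le J\le110$. We show by induction that $\mathsf H(C_j)$ fails at side $D_j$ with probability at most $\delta_j$, where $C_j$ is a constant. We may take $\delta_0=CR^{-1/2}$.

Let $\mathfrak B$ have side $D=D_j$. Define $\hat c$ using $\hat S^Q$, where $Q$ is the concentric cube three times as large. Square roots of cuts are Lipschitz in the Hilbert–Schmidt norm. So Lemma 5.3 gives

$$\mathbb E\sum_{e\subset\mathfrak B}(c_e-\hat c_e)^2\le\frac{CN(Dr)^{d-2}}{\gamma\kappa n}\le CD^{d-2}R^{-0.98}.$$

This sum is at most $\kappa D^{d-1}$, except with probability $CR^{-0.97}$. When it is, $\mathsf H(C_0)$ for either of $c,\hat c$ implies $\mathsf H(3C_0)$ for the other.

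Now cover a cube of side $bD=D_{j+1}$ by the subcubes of side $D$ with corners in $(D/2)\mathbb Z^d$. Call a subcube *bad* if it fails $\mathsf H(9C_j)$. A bad subcube has large discrepancy, or else $\hat c$ fails $\mathsf H(3C_j)$ on it. The latter events have probability at most $\delta_j+CR^{-0.97}$, and each is independent of all but boundedly many others. Apply Markov's inequality to the first kind and Chebyshev's to the second. There are at most $\kappa b^{d-1}$ bad subcubes, except with probability

$$C\kappa^{-1}bR^{-0.97}+C\kappa^{-2}b^{2-d}(\delta_j+R^{-0.97})\le CR^{-0.85}+CR^{-0.03}\delta_j=:\delta_{j+1}.$$

Here we used $d\ge3$.

On this event, fix $\mathcal A$, let $\Sigma$ be its weighted boundary in the large cube, and color each subcube by its majority. If two neighboring subcubes have different colors, then one of them has minority at least $D^d/4$. That subcube is bad or contains weighted boundary at least $cD^{d-1}$. So there are at most $C(\kappa b^{d-1}+D^{1-d}\Sigma)$ such pairs. By the Cheeger inequality for a lattice cube, the rarer color occurs at most $Cb$ times as often. Adding the minorities inside the subcubes gives $\mathsf H(C_{j+1})$.

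Finally, $\delta_J\le R^{-0.7}$. The last claim follows by applying (8.3) to sets of cells that are not good. ∎

### 8.3. Proof of Proposition 8.2

Primes refer to the new scale. The bound on $\mathbb P(|P'\cap q'|<n'/2)$ follows from Chebyshev's inequality, since $U$ has range $Cr$.

Let $\mathcal Q$ be a sublattice of the new cells with spacing eight. Put $\gamma'=c_0\gamma R/R'$ and $\kappa'=C_0\kappa$, with $c_0$ small and $C_0$ large. For $f:P'\to[0,1]$, define

$$\Psi(f)=\sum_{q'\in\mathcal Q}\Big[\frac12\sum m_xf_x(1-f_x)-2\gamma'\Big(\min\Big\{\sum f_x,\sum(1-f_x)\Big\}-\kappa'n'\Big)_+\Big],$$

where the inner sums run over $x\in P'\cap q'^1$. Set $\Psi=\infty$ for other $f$. This is the minimum of $2^{|\mathcal Q|}$ functions as in Lemma 7.1(2), with $\epsilon=1/2$.

*Upper bound on $J'$.* For each $q'\in\mathcal Q$ with $\Delta_{q'}(\gamma';P')>\kappa'n'$, take a maximizing set. Multiply its indicator by a $1/r'$-Lipschitz cutoff that equals one on $q'^1$ and vanishes outside $q'^2$. Testing with the sum of these functions gives

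$$J'\le-2\gamma'\sum_{q'\in\mathcal Q}\big(\Delta_{q'}(\gamma';P')-\kappa'n'\big)_++Cr'^{-2}\sum_{x,y}K'_{xy}|x-y|^2.\tag{8.4}$$

By (5.3), the last term has mean at most $C\mathcal N'/R'^2$.

*Lower bound on $J$.* Fix $f:P\to[0,1]$, and a cube $\mathfrak B=q'^1$ that satisfies (8.3). For each old cell $q\in\mathfrak B$, let

$$e_q=\sum_{x\in P\cap q^2}e_x(f),\qquad w_q=\sum_{x\in P'\cap q}m_xf_x(1-f_x),\qquad\mathfrak E=\sum_{q\in\mathfrak B}(e_q+w_q+\mathrm{err}_q).$$

We claim that

$$\min\Big\{\sum_{P'\cap\mathfrak B}f_x,\sum_{P'\cap\mathfrak B}(1-f_x)\Big\}\le C\kappa n'+\frac{C\Lambda}{\gamma\sqrt M}\,\mathfrak E.\tag{8.5}$$

First we show that $f$ is nearly constant on $P'\cap q$ when $q$ is good. Let $Y_q$ count the $x\in P'\cap q$ with $|f_x-F_q|>1/10$, and set $g_x=\sum_yK_{xy}\mathbf 1_{|f_y-F_q|>1/20}$. A port counted by $Y_q$ with $m_x\ge m_*$ has $e_x(f)+g_x\ge c$. Also, $g_x\le C(e_x(f)+|f_x-F_q|)$ for every $x$. The definition of $\mathrm{err}_q$ lets us replace $\sum_{P'\cap q}g_x$ by $M^{-1}\sum_{U\cap q}g_x$. Using (8.1) with $\gamma/8$, we get

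$$Y_q\le C\Big(e_q+\mathrm{err}_q+\frac{\kappa n+\gamma^{-1}\sqrt{ne_q}}M\Big)\le C\Big(e_q+\mathrm{err}_q+\frac{\kappa n}M\Big).\tag{8.6}$$

The second step uses $\gamma^2\kappa M\ge1$.

Call a good cell *intermediate* if $F_q\in[1/4,3/4]$. In such a cell, every port of $P'$ that is not counted by $Y_q$ and has $m_x\ge m_*$ contributes at least $c$ to $w_q$. By (8.6), there are at most $CM\mathfrak E/n$ intermediate cells.

Next let $q,\tilde q$ be adjacent good cells. For $t$ strictly between $F_q$ and $F_{\tilde q}$, the set $\{f>t\}$ has opposite majorities in $U\cap q^1$ and $U\cap\tilde q^1$. These sets share at least $n/2$ ports, so one of the two minorities is at least $n/4$. The corresponding cut is therefore at least $c\gamma n$. Integrating in $t$ gives

$$|F_q-F_{\tilde q}|^2\le C\frac{e_q+e_{\tilde q}}{\gamma^2n}.\tag{8.7}$$

Consider an adjacent pair of good cells separated by $\{F>t\}$, where $t\in[1/3,2/3]$. It contains an intermediate cell, or else $|F_q-F_{\tilde q}|\ge1/2$. By (8.7) and Cauchy–Schwarz, the number of such pairs, averaged over $t$, is at most

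$$C\Big(\frac{M\mathfrak E}n\cdot\frac{\mathfrak E}{\gamma^2n}\Big)^{1/2}+\frac{C\mathfrak E}{\gamma^2n}\le\frac{C\sqrt M\,\mathfrak E}{\gamma n}.$$

Apply (8.3) at a value of $t$ that attains this bound. After possibly replacing $f$ by $1-f$, all but $C\kappa|\mathfrak B|+C\Lambda\sqrt M\mathfrak E/(\gamma n)$ cells are good and have $F_q\le2/3$. Each exceptional cell contributes at most $2n/M+\mathrm{err}_q$ to $\sum_{P'}f_x$. Every other cell contributes at most $Y_q+Cw_q+\mathrm{err}_q$. This proves (8.5).

Since $\Lambda/\sqrt M=R'/R$, we may choose $c_0$ and $C_0$ so that (8.5) gives

$$J\ge-C\gamma'n'\,\#\{q'\in\mathcal Q:\ (8.3)\text{ fails on }q'^1\}-C\sum_q\mathrm{err}_q.$$

Combine this with (8.2), (8.4), and Lemmas 7.1(2) and 8.3. By stationarity,

$$\mathbb E\big(\Delta_{q'}(\gamma';P')-\kappa'n'\big)_+\le Cn'\Big(R^{-0.7}+\frac1{\gamma'R'^2}+R^{-30}\Big)\le R'^{-3/5}n'.\qquad∎$$

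### 8.4. Pruning

Proposition 8.2 increases $\kappa$. The next lemma restores it by discarding a few ports.

**Lemma 8.4.** Let $P$ be $r$-local and $\gamma\ge R^{-1.01}$. There is a set $Z\subset P$ as in Definition 8.1(3), and there are variables $Y_q\ge0$ with $\mathbb EY_q\le R^{-0.9}n$, such that

$$|Z\cap q|\le8\sum_{\tilde q\subset q^1}\Delta_{\tilde q}(\gamma;P)+Y_q,\qquad\Delta_q(\gamma/8;P\setminus Z)\le Y_q.$$

*Proof.* Let hats denote quantities computed from $\hat S^{q^3}$. Write $|A|_1=|A\cap q^1|$ and $\hat\Delta=\hat\Delta_q(\gamma/2;P)$. If $\hat\Delta>|P|_1/8$, let $Z_q=P\cap q^1$. Otherwise, let $A_0$ maximize $|A|_1-4\gamma^{-1}\widehat{\operatorname{cut}}_{q^2}(A)$ subject to $|A|_1\le|P|_1/2$, and let $Z_q=A_0\cap q^1$. Comparison with the empty set gives $|A_0|_1\le2\hat\Delta$. In both cases $|Z_q|\le8\hat\Delta$.

We claim that $|A\setminus Z_q|_1\le4\gamma^{-1}\widehat{\operatorname{cut}}_{q^2}(A)$ whenever $|A|_1\le|P|_1/2$. Only the second case needs proof. If $|A\cup A_0|_1\le|P|_1/2$, the claim follows from the maximality of $A_0$ and the subadditivity of cuts. Otherwise $|A|_1\ge|P|_1/4\ge2\hat\Delta$, and it follows from the definition of $\hat\Delta$.

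Let $Z=\bigcup_qZ_q$. Each of $\operatorname{cut}_{q^2}$ and $\widehat{\operatorname{cut}}_{q^2}$ is at most twice the other plus $2\sum_{x,y\in q^2}|S_{xy}-\hat S_{xy}|^2$. By Lemma 5.3, this sum has mean at most $Cn/R^2$. Dividing by $\gamma$ gives both bounds. ∎

## 9. The Induction on Scales

The parameter $\theta$ in Lemma 6.3 deteriorates with time. In Section 9.1 we use connectivity to renew it, and in Section 9.2 we close the induction.

### 9.1. Renewal of Small Entries

**Lemma 9.1.** Let $(P,P)$ be $(\gamma,\kappa)$-admissible. Let $\vartheta=R^{-k'}$ for a constant $k'$, and suppose $n\ge R^{2k'+25}$. Then there is a deterministic $t\in[\log M,2\log M]$ such that, after thinning for time $t$,

$$\mathbb E\sum_{x,y}K_{xy}\mathbf 1_{K_{xy}\ge R\vartheta}\le C(k')(\log R)^{-1/2}\mathcal N_t.$$

*Proof.* We show that entries above $\vartheta$ form few triangles at every such time. We then show that, at some time, they must form many triangles unless they carry little mass.

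*Step 1: rapid mixing.* Fix $t\in[\log M,2\log M]$, with port set $P_t$ and conductances $K^t$. In this step, $K$ and $m$ refer to time zero. Apply Lemma 7.1(2) with $P'=P_t$ and

$$\Psi(f)=-(1-R^{-1})\sum_{x\in P_t}m_xf_x^2+2\sum_q\Big|\sum_{x\in P_t\cap q}m_xf_x\Big|.$$

A minimizer $f$ for $J$ has $\mathcal E(f)\le|P_t|$, since $J\le0$. We have $\mathcal E(f)\ge\sum_{x\in P_t}e_x(f)-2K(P_t,P_t)$. For $x\in q$,

$$e_x(f)\ge m_xf_x^2-2m_xf_xF_q-2\sum_yK_{xy}|f_y-F_q|.$$

Therefore, by (8.1),

$$-J\le2K(P_t,P_t)+C\sum_q\mathrm{err}_q+Ce^{-t}\Big(\sum_q\Delta_q(\gamma;P)+\gamma^{-1}\sqrt{|P||P_t|}\Big).$$

The right side has mean at most $CR^{-1/200}\mathcal N_t$. Both parts of Lemma 7.1 now give

$$\mathbb E\sup_{|f|\le1}\Big(\langle f,K^tf\rangle-2\sum_q\Big|\sum_{x\in P_t\cap q}m_xf_x\Big|\Big)\le CR^{-1/200}\mathcal N_t.\tag{9.1}$$

*Step 2: few triangles.* From here on, $K$ refers to time $t$. Let $K^\vartheta_{xu}=K_{xu}\mathbf 1_{K_{xu}\ge\vartheta}$. Test (9.1) with $f_x=\sin(\sum_u(K^\vartheta_{xu})^{1/2}g_u)$, where the $g_u$ are independent standard Gaussians. Then $\mathbb E_gf_xf_y\ge e^{-1}\sum_u(K^\vartheta_{xu}K^\vartheta_{uy})^{1/2}$. Each $f_x$ is centered and is correlated with at most $\vartheta^{-2}$ others. So the sum over a cell in (9.1) has mean modulus at most $C\vartheta^{-1}|P_t\cap q|^{1/2}$. By the lower bound on $n$,

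$$\mathbb E\sum_{x,u,y}(K^\vartheta_{xu}K^\vartheta_{uy})^{1/2}K_{xy}\le CR^{-1/200}\mathcal N_t.\tag{9.2}$$

*Step 3: entropy production.* Now $m$ also refers to time $t$. Set $w(v)=\log(1+v/\vartheta)$ and $\mathsf H=\sum_{x,y}K_{xy}w(K_{xy})$. For a triple $(x,u,y)$, let

$$\pi=\frac{K_{xu}K_{uy}}{m_u},\qquad\tilde K=K_{xy}+\frac{K_{xu}K_{uy}}{m_u^2}.$$

The Hessian of $z\mapsto|z|^2w(|z|^2)$ is at most $2w(|z|^2)+C$. By Taylor's formula and (5.2), closing $u$ raises the $(x,y)$ term of $\mathsf H$ on average by at most $\pi(w(\tilde K)+C)$. It also removes row and column $u$. Since $\mathsf H=\sum\pi w(K_{uy})$,

$$\frac d{dt}\mathbb E[e^t\mathsf H]\le e^t\,\mathbb E\sum\pi\big(w(\tilde K)-w(K_{uy})+C\big).$$

We have $w(\tilde K)-w(K_{uy})\le K_{xy}/K_{uy}+\log(1+1/m_u)$. So the positive parts contribute at most $C|P_t|$ to the sum. Also $0\le\mathsf H\le C(k')|P_t|\log R$. Integrating over $[\log M,2\log M]$, we find a time $t$ with

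$$\mathbb E\sum\pi\big(w(K_{uy})-w(\tilde K)\big)_+\le C(k')\mathcal N_t.\tag{9.3}$$

*Step 4: conclusion.* Let $b=R^{1/1000}$, and consider the triples with $K_{uy}\ge K_{ux}\ge R\vartheta$. Those with $m_u<1/b$ have total $\pi$-mass at most $|P_t|/b$. Every other such triple falls into one of three classes.

- If $\tilde K\le K_{uy}/b$, then $w(K_{uy})-w(\tilde K)\ge\log(b/2)$, and we use (9.3).
- If $K_{xy}\ge K_{uy}/(2b)$, then $\pi\le2b^2(K_{xu}K_{uy})^{1/2}K_{xy}$, and we use (9.2).
- Otherwise $K_{ux}\ge1/(2b^3)$. These triples have mass at most $2b^3\mathcal I$, and we use Lemma 7.1(1).

By symmetry in $x$ and $y$, it follows that

$$\mathbb E\sum_u\Big(\sum_yK_{uy}\mathbf 1_{K_{uy}\ge R\vartheta}\Big)^2\le\frac{C(k')\mathcal N_t}{\log R}.$$

The lemma follows from Cauchy–Schwarz. ∎

### 9.2. The Inductive Step

The constants $k_1,k_2$ below depend only on $d$ and $\rho_*$. They are chosen in the proof of Proposition 9.3.

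**Definition 9.2.** A port set $P$ is in the *state* $(p,r,R;\gamma,\rho,\nu)$ if the following hold at the scale $(p,r,R)$.

1. It is $r$-local, is at density $p$, and uses the clocks only up to time $\log(1/p)$.
2. We have $\mathbb E|P|\ge\nu\mathcal N$ and $n\ge R^{k_2}$.
3. It is $(\rho,R^{-4k},R^{-k_1})$-fine.
4. The pair $(P,P)$ is $(\gamma,R^{-1/150})$-connected.

**Proposition 9.3.** Let $R$ be large, and set $\varepsilon_R=(\log R)^{-1/8}$. Suppose $P$ is in the state $(p,r,R;\gamma,\rho,\nu)$, with $R^{-1.005}\le\gamma\le R^{-1}$, $\nu\ge0.7$, and $\rho+\varepsilon_R\le\rho_*$. Let $R'$ be the largest power of two not exceeding $R^{1+1/k_2}$. Then some $P'\subset P$ is in a state

$$(p',r',R';\ c\gamma R/R',\ \rho+\varepsilon_R,\ \nu-\varepsilon_R)\qquad\text{with }p'\le p/R.$$

*Proof.* Let $P_t$ be the thinning of $P$, and set $t_3=10k\log M$. We select a set $X$ of unwanted ports early on. We close it only at time $t_3$, when the cells have become much larger than its range of dependence.

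*Step 1: connectivity up to time $t_3$.* Choose $k_1$ large. By Lemma 6.3(1), (2), and (6.2), each $P_t$ with $t\le t_3$ is $R^{-k}$-quiet. It also has on average at most $R^{-k}\mathcal N_t$ ports with $m_x<m_*$. So we may apply Proposition 8.2 a total of $10k$ times, with $R'=R$ and with $U$ equal to the whole port set. The pair $(P_{t_3},P_{t_3})$ is then $(c\gamma,CR^{-1/150})$-connected, with cell side $r_3=rR^{50k}$.

*Step 2: selecting $X$.* Let $k'$ be large in terms of $k_1$, and set $k_2=2k'+25$. Let $t_1$ be the time given by Lemma 9.1, and let $t_2=t_1+16k\log R$. Tile the torus by cubes $Q$ of side $\ell=rR^{21k}$, and form $\hat S=\bigoplus_Q\hat S^Q$ at time $t_1$. In Lemma 5.3, discard the rows within distance $w$ of $Q^c$ and optimize $w$. At any time $t\in[t_1,t_2]$ of the procedure below, this gives

$$\mathbb E\sum_{x,y}|S_{xy}-\hat S_{xy}|^2\le C(pe^{-t}\ell^2)^{-1/3}\mathcal N_t\le R^{-8k}\mathcal N_t.\tag{9.4}$$

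Let $D$ consist of the off-diagonal entries of $\hat S$ with squared modulus below $4R\vartheta$, and let $B=\hat S-D$. By Lemma 9.1, (9.4), and the fineness of $P_{t_1}$,

$$\mathbb E\Phi_\rho\le C(\log R)^{-1/2}\mathcal N_{t_1},\qquad\mathbb E\Theta\le4R\vartheta\,\mathcal N_{t_1}.$$

Run the procedure of Lemma 6.3(3) on $\hat S$ from $t_1$ to $t_2$, with $\rho'=\rho+\varepsilon_R$. When the additional clock of a flagged port $u$ rings, check whether $u\in P_{t_3}$. If not, close $u$. If so, put $u$ in $X$ and delete it from the decomposed matrix, without looking at $V_u$. Ports of $X$ remain open in (9.4). In this way $X\subset P_{t_3}$ is prescribed for $P_{t_3}$ and has range $C\ell$.

Let $P^*$ be the set of ports that are neither closed nor deleted at time $t_2$. Their remaining clocks have not been consulted, and thinning $P^*$ until time $t_3$ gives $P_{t_3}\setminus X$. Closing $X$ changes $S$ by rank at most $|P_{t_3}|$, whose mean is at most $R^{-8k}\mathcal N_{t_2}$. So Lemma 6.3(3) and (9.4) show that $P^*$ is $(\rho',CR^{-8k},R^C\vartheta)$-fine, where the exponent $C$ does not depend on $k'$. They also show that

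$$\mathbb E|P^*|\ge\big(\nu-C(\log R)^{-1/4}\big)\mathcal N_{t_2}.$$

*Step 3: the new state.* Let $Z$ be given by Lemma 8.4 for $P_{t_3}$, and set $U=P_{t_3}\setminus(X\cup Z)$. The set $P_{t_3}\setminus X$ has range $C\ell\le r_3/R$, so its count in a cell is concentrated by Chebyshev's inequality. By Step 1 and Lemma 8.4, the pair $(P_{t_3},U)$ is $(c\gamma,R^{-1/100})$-admissible. Let $P'$ be given by Proposition 8.2, with the stated $R'$.

Property (4) holds because $CR^{-1/100}\le R'^{-1/150}$. Property (1) holds by construction. For (2), the set $Z$ has mean size at most $CR^{-1/150}\mathcal N_{t_3}$. Also $n'\ge Rn\ge R'^{k_2}$, since each use of Proposition 8.2 multiplies $n$ by $\Lambda^d/M\ge R^5$.

For (3), obtain $P'$ from $P^*$ by thinning, closing $Z$, and thinning again. Apply Lemma 6.3(1) and (2), with $t=8k\log R$ in the latter. Then $P'$ is $(\rho',R^{-6k},R^C\vartheta)$-fine, which suffices if $k'$ is large. ∎

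## 10. The Initial Scale

Here we use the assumption $\lambda>1$ to produce a first state. Section 10.1 treats the tree, and Sections 10.2 and 10.3 derive connectivity from it. In this section $P$ is a Bernoulli set of density $p$.

### 10.1. Instability of the Real Solution

On the tree, give each vertex the potential $\mathcal V=-\mathrm i\delta$ with probability $p$, and a Cauchy potential otherwise. At $E+\mathrm i\eta$, the resolvent entry at the root is

$$G=-1/Y,\qquad Y=E+\mathrm i\eta-\mathcal V+\Sigma,\qquad\Sigma=\sum_j\xi_jG_j.$$

By (F1), $\mathbb E(-\mathrm iG)^{\alpha/2}=y(E+\mathrm i\eta+\mathrm i\delta)$. So $\mathbb E|G|^{\alpha/2}\le C$. The real and imaginary parts of $\Sigma$ are therefore $\frac\alpha2$-stable with bounded scales.

**Lemma 10.1.** We have $\mathbb E(\operatorname{Im}G)^{\alpha/2}\ge c$, uniformly in $E\in I$ and $p,\eta\in(0,1]$. Thus $\operatorname{Im}\Sigma$ is a positive stable variable with scale bounded below.

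*Proof.* Suppose this moment tends to zero along a sequence on which $E$ converges. Since $Y$ is tight, $p$ and $\eta$ tend to zero. Let $z=E+\mathrm i\delta$ at the limit. The moments $\mathbb E(\operatorname{Re}G)_\pm^{\alpha/2}$ converge to the numbers $a,b$ associated with $y(z)$. So $Y$ converges in law to $X_z$.

Let $\varrho$ be the law of $\arg G$ weighted by $|G|^{\alpha/2}$. For $t\in(0,1)$, set

$$\nu_\sigma(t)=\varrho\{\theta:\ \sigma\cos\theta>0,\ \sin\theta>t\}.$$

This is positive, since $Y$ can lie arbitrarily close to the imaginary axis on either side. The points $\xi_jG_j=we^{\mathrm i\theta}$ form a Poisson process of intensity $\frac\alpha2w^{-1-\alpha/2}dw\,\varrho(d\theta)$. Each satisfies $\sin\arg G\ge w\sin\theta/|Y|$. For fixed $\varepsilon>0$, let $\mathscr A$ be the event that no point has both $w\ge\varepsilon$ and $\sin\theta\ge\varepsilon$. Its probability tends to one. The Mecke formula, applied to configurations with exactly one such point, gives

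$$\nu_\sigma(t)\ge\int_{\sin\theta\ge\varepsilon}\varrho(d\theta)\ \frac\alpha2\int_\varepsilon^\infty\mathbb E\Big[|\tilde Y|^{-\alpha/2};\ \sigma\operatorname{Re}\tilde Y<0,\ w\sin\theta>t|\tilde Y|,\ \mathscr A\Big]\frac{dw}{w^{1+\alpha/2}},$$

where $\tilde Y=Y+we^{\mathrm i\theta}$.

Fix a large $h$. Then choose $t_2$ small, any $t_1\in(0,t_2)$, and $\varepsilon<t_1/h$ small. We claim that, far along the sequence and for all $t\in[t_1,t_2]$, the integrand of $\varrho$ is at least

$$(1-h^{-1})\int_{1/h}^h\mathbf 1_{u\sin\theta>t}\,k_{\sigma\sigma'}(u)\frac{du}u,\qquad\sigma'=\operatorname{sgn}\cos\theta.$$

If $\sin\theta$ is below a threshold depending only on $h$, this follows from (4.1) and weak convergence, by compactness in the ratio $t/\sin\theta\in[1/h,h]$ and monotonicity below that range. Above the threshold, small values of $w$ contribute an amount that diverges as $t_2\to0$. This holds for either $\sigma$, since $X_z$ has a positive density. Hence

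$$\nu_\sigma(t)\ge(1-h^{-1})\sum_{\sigma'}\int_{1/h}^hk_{\sigma\sigma'}(u)\,\nu_{\sigma'}(t/u)\frac{du}u\qquad\text{for }t\in[t_1,t_2].$$

So $t^{1/2}\nu_\sigma(t)$ is a positive supersolution for multiplicative convolution with $(1-h^{-1})u^{1/2}k(u)\mathbf 1_{[1/h,h]}(u)$. By Lemma 4.1, this operator is symmetric on $L^2([t_1,t_2],dt/t;\mathbb R^2)$. Schur's test bounds its norm by one. Test it on constant vectors, and let $t_1\to0$ and then $h\to\infty$. We obtain $\|\mathsf M_1\|\le1$, which contradicts $\lambda(z)>1$. ∎

### 10.2. Diffusive Spreading

Let $Q_0$ be a cube of side $\ell_0\in[p^{-1/2},2p^{-1/2}]$, and set $n_0=Np\ell_0^d$.

**Lemma 10.2.** Fix $\varepsilon>0$. For small $p$, the following hold with probability tending to one as $N\to\infty$. The constants do not depend on $p$.

1. In a given block $j$, at most $\varepsilon Np$ ports have $m_x<c(\varepsilon)$. Moreover, $\sum_{x\in P\cap j}\sum_{|y-x|>C(\varepsilon)\ell_0}K_{xy}\le\varepsilon Np$.
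2. Distinct blocks $j,j'$ of $Q_0$ satisfy $K(P\cap j,P\cap j')\ge cNp^{1+d/2}$.

*Proof.* By Lemma 5.1(3), taking $\eta>0$ changes $S$ by a mean trace norm of at most $C\eta/p$ per port. For fixed $\eta$, by (F4), block averages converge in probability to expectations on the tree whose root is a port. So it suffices to bound those expectations as $\eta\to0$.

On the tree, $m_0\ge4\delta|G|^2\operatorname{Im}\Sigma$. Statement (1) therefore follows from Lemma 10.1 and (5.3). We also get $\mathbb E\sum_vK_{0v}\ge c$.

For (2), we claim that each generation contributes at most $Cp$ to this sum. For a vertex $v$, write $G_{0v}=g_v/(w_v+\Sigma_v-\mathcal V_v)$. Here $\Sigma_v$ is the self-energy from the descendants of $v$. The pair $(g_v,w_v)$ is independent of $(\Sigma_v,\mathcal V_v)$, and $w_v\in\mathbb H$. Iterating the imaginary part of the recursion gives $\sum_{|v|=i}|G_{0v}|^2\operatorname{Im}\Sigma_v\le\operatorname{Im}G\le1/\delta$. By (F1) and Jensen's inequality, replacing $\mathcal V_v$ by $-\mathrm i\delta$ can only lower the mean of $|G_{0v}|^2$. So the claim follows from

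$$\mathbb E\frac1{|w+\Sigma+\mathrm i\delta|^2}\le C\,\mathbb E\frac{\operatorname{Im}\Sigma}{|w+\Sigma+\mathrm i\delta|^2}\qquad\text{for }w\in\mathbb H.$$

To prove this bound, set $t=1+|w|$. The left side is at most $Ct^{-1-\alpha/2}$, by the tail bound for the density of $\operatorname{Re}\Sigma$. The right side is at least $ct^{-1-\alpha/2}$, because Lemma 10.1 gives $\mathbb P(\operatorname{Im}\Sigma\ge t,\ |\Sigma|\le Ct)\ge ct^{-\alpha/2}$.

Thus the generations below $c/p$ carry a small part of the mass. So do those above $C/p$, by (5.3), since their blocks are distributed as a random walk. The local central limit theorem for the generations in between gives (2). ∎

### 10.3. Mixing Within Blocks

It remains to rule out several interpenetrating networks that are weakly coupled to each other.

**Lemma 10.3.** For each $\varepsilon>0$ there exist $c_1,C_1>0$ with the following property. Let $Q_1$ be the $C_1\ell_0$-neighborhood of $Q_0$, let $p$ be small, and suppose $\mathbb E\mathcal I(S)\le\iota\mathcal N$. Then every $A\subset P$ with $\operatorname{cut}_{Q_1}(A)\le c_1n_0$ has $\mu(A;P\cap Q_0)\le C\varepsilon n_0$. This holds outside an event whose probability tends to zero as $N\to\infty$ and then $\iota\to0$.

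*Proof.* Assign the ports of $Q_0$ independently to $2/\pi$ groups, where $\pi$ is a small constant chosen last. Let $\Pi$ be the union of two groups, and set $O=(P\cap Q_1)\setminus\Pi$. For $x\in\Pi$ and a small constant $m_1$, define

$$q_1(x)=K(x,O\cap A),\qquad q_0(x)=K(x,O\setminus A),\qquad\varphi(x)=\min(q_0(x),q_1(x))+(m_1-m_x)_+.$$

Let $\mathbb E'$ integrate only the rows of $T$ indexed by $\Pi$. By (F3), changing one row changes each of the vectors $q_0,q_1,\varphi$ by at most $C$ in $\ell^1$.

*Step 1: a fixed set.* We claim that if $\mathbb E'q_0(x)$ and $\mathbb E'q_1(x)$ are at least $\varepsilon_1$, then $\mathbb E'\varphi(x)\ge c_2m_1$, where $c_2$ depends only on $\varepsilon_1$.

The ports of $\Pi$ in one block are exchangeable. By the $\ell^1$ bound, their averages are concentrated, and decoupling one of them changes the others by $o(1)$ in mean. So for another port $x'\in\Pi$ in the block of $x$, we have $\mathbb E'[q_0(x)q_1(x')]\ge\varepsilon_1^2-o(1)$. This remains true if each factor is computed with the other port decoupled.

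Let $G'$ be the resolvent of $H_P$ with $x$ and $x'$ removed, and let $h,h'$ be their independent rows. For a port with row $h$, Schur's formula gives

$$q_i=4\delta^2|G_{xx}|^2\|h\|_i^2,\qquad m_x=4\delta^2|G_{xx}|^2\|h\|^2,\qquad|G_{xx}|\le\frac1{\delta(1+\|h\|^2)}.$$

Here $\|h\|_0,\|h\|_1,\|h\|$ are the $\ell^2$ norms of $G'h$ on $O\setminus A$, on $O\cap A$, and on all remaining ports. So with probability at least $c$, we have $\|h\|_0,\|h'\|_1\ge c$ and $\|h\|,\|h'\|\le C$.

For each $i$, the bound $\|h+th'\|_i<c/6$ can then hold for at most one $t\in\{1,2,3\}$. Hence some $t$ works for both values of $i$. By stability, $(1+t^\alpha)^{-1/\alpha}(h+th')$ has the law of $h$. So $\min(q_0,q_1)\ge cm_x$ with probability at least $c$, which proves the claim.

*Step 2: uniformity in $A$.* Take $c_1=\pi^2$. Resample the rows indexed by $\Pi$, and let $\tilde K$ be the resulting conductances restricted to $Q_1$. By (F3), every $A$ under consideration has $\tilde K$-cut at most $C\pi n_0$. Equivalently,

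$$\sum_y\big|\tilde K(y,Q_1)\mathbf 1_A(y)-\tilde K(y,A)\big|\le C\pi n_0.$$

With high probability, $\sum\tilde K_{xy}^2\le\iota^{1/2}n_0$. As in Lemma 7.1, the vectors $\tilde K\mathbf 1_A$ then have an $\ell^1$ net of accuracy $\pi n_0$ and size $e^{o(1)n_0}$, where $o(1)\to0$ with $\iota$. So there is a family of $e^{o(1)n_0}$ sets $A_*$, not depending on the original rows, such that each $A$ has a representative with $\sum_{y\in A\triangle A_*}\tilde K(y,Q_1)\le C\pi n_0$.

By (F3), the same bound holds with $K$ in place of $\tilde K$. Also $K(y,\Pi)=\pi K(y,Q_0)$ up to a total error $o(1)n_0$, by a variance bound. Hence replacing $A$ by $A_*$ changes $q_0,q_1,\varphi$ by at most $C\pi|\Pi|$ in $\ell^1$.

For fixed $A_*$ and $F\in\{q_0,q_1,\varphi\}$, McDiarmid's inequality gives

$$\sum_j\Big|\sum_{x\in\Pi\cap j}\big(F(x)-\mathbb E'F(x)\big)\Big|\le\pi|\Pi|,$$

except with probability $e^{-c\pi^3n_0}$. We take a union bound over the $A_*$.

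*Step 3: conclusion.* Using Lemma 10.2(1), choose the constants in the following order.

- Choose $m_2$ so that a fraction at most $\varepsilon$ of ports has $m_x<2m_2$.
- Choose $C_1$ so that the conductance leaving $Q_1$ is at most $\varepsilon m_2$ per port, and set $\varepsilon_1=\varepsilon m_2$.
- Choose $m_1$ so that a fraction at most $\varepsilon c_2$ of ports has $m_x<m_1$.
- Choose $\pi$ small.

Then $\sum_\Pi\varphi\le3\varepsilon c_2m_1|\Pi|$. By Steps 1 and 2, the blocks in which both conditional means are at least $\varepsilon_1$ contain at most $C\varepsilon|\Pi|$ ports of $\Pi$. Over the other blocks, $\sum_j\min_i\sum_{\Pi\cap j}q_i\le2\varepsilon m_2|\Pi|$. All but $C\varepsilon|\Pi|$ ports of $\Pi$ send conductance at least $m_2$ to their own side of $O$. Therefore $\sum_j\mu(A;\Pi\cap j)\le C\varepsilon|\Pi|$.

Every two ports lie in some choice of $\Pi$. Counting the pairs in a common block that $A$ separates gives $\sum_j\mu(A;P\cap j)\le C\varepsilon n_0$. So $A\cap Q_0$ is within $C\varepsilon n_0$ ports of a union $A^\sharp$ of blocks, and $\operatorname{cut}_{Q_0}(A^\sharp)\le C\varepsilon n_0$. Lemma 10.2(2) gives $\operatorname{cut}_{Q_0}(A^\sharp)\ge c\mu(A^\sharp;P\cap Q_0)$, which finishes the proof. ∎

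### 10.4. Proof of Proposition 3.1

By Lemma 10.2(1), fix $\rho_1<1$ such that a fraction at most $1/100$ of ports has $|S_{xx}|>\rho_1$. Choose $\rho_1<\rho_0<\rho_*<1$. This fixes $k_1$ and $k_2$. We then take $R$ large, then $\iota$ small, and finally $N$ large.

*Choice of density.* Thin the set of all sites, keeping one site $x$ open. Then $S_{xx}$ is a martingale bounded by one, with variance rate at least $\sum_uK_{xu}^2$. By the pigeonhole principle, there are densities $p\le\iota^3p_1$ and $p_1\le\iota$, bounded below in terms of $\iota$ only, such that

$$\mathbb E|S_{xx}(p)-S_{xx}(p_1)|^2\le\iota,\qquad\mathbb E\mathcal I(S(p))\le\iota\mathcal N.$$

Let $P$ be the Bernoulli set at density $p$. Take $r=R\ell_0$, with $\ell_0$ a power of two. Apply Lemma 6.1 with $\rho=\infty$, with $B$ the diagonal of $S$, and with $a$ small. It gives $\mathbb E\mathcal I\le C(a+e^{C_at}\iota)\mathcal N$ at time $t$. So $P$ is $\iota'$-quiet, where $\iota'\to0$ with $\iota$.

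*Connectivity.* Apply Lemma 10.3, with a small constant $\varepsilon$, to the half-overlapping cubes of side $\ell_0$ in $q^1$. The coloring argument of Lemma 8.3, now with no bad subcubes, shows that $\Delta_q(c/R;P)\le C\varepsilon n$ with probability at least $1-R^{-2}$. Here $c$ does not depend on $R$. Let $Z$ be given by Lemma 8.4.

Next form the local approximations $\hat S(p_1)$ on a tiling by cubes of side $\ell_0$. As in (9.4), their mean squared error per port is at most $C\iota$. Let $X$ be the set of $x\in P$ with $|\hat S_{xx}(p_1)|>\rho_0$, and set $U=P\setminus(X\cup Z)$. Then $\mathbb E|U|\ge0.8\,\mathcal N$, and $(P,U)$ is $(c/R,R^{-1/100})$-admissible.

*The first state.* Let $P'$ be given by Proposition 8.2 with $R'=R$. Split $S'$ into its diagonal and off-diagonal parts. By Lemma 7.1(1), $P'$ is $(\rho_0,R^{-4k},R^{-k_1})$-fine once $\iota$ is small. For large $N$, it is therefore in a state with parameters $(c/R,\rho_0,0.8)$.

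*Iteration.* Now fix $N$, and apply Proposition 9.3 repeatedly. The values $R_j$ grow doubly exponentially, while $\gamma_jR_j\ge c^{j+1}$ and $\sum_j\varepsilon_{R_j}\le C\varepsilon_R$. So its hypotheses persist if $R$ is large. For large $L$ we obtain port sets at arbitrarily small densities $p_j$. By (6.2), they satisfy $\mathbb E\sum_xm_x\ge\frac12m_*p_jNL^d$.

Each of these sets is obtained by a procedure from the Bernoulli set of density $p_j$, and $\sum_xm_x$ is a supermartingale. So the same bound holds for that Bernoulli set. Finally, $\mathbb E[m_x\mid x\in P]$ is nondecreasing in $p$, since $S_{xx}$ is a martingale under thinning. ∎

# Chapter 3. Localization

In this chapter $d\ge1$ and $\lambda(E+\mathrm i\delta)<1$ on $I$. By continuity, fix $s\in(\alpha,1)$ and $\varpi>0$ such that the Perron eigenvalue of $\mathsf M_s$ is at most $e^{-3\varpi}$ on $I$. We now let $k=\lceil(\log N)^2\rceil$, and until Section 12.3 we work on the torus of side $L=10k^2$. We always assume $N^{-3/2}\le\eta\le N^{-1/10}$.

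## 11. The One-Step Estimate

### 11.1. A Harmonic Weight

Set $\chi=(s+\alpha)/2$, and let $(v_+,v_-)$ be a positive left Perron vector of $\mathsf M_s$. Define

$$\phi(re^{\mathrm i\theta})=r^\chi\,\frac{v_+\sin\chi(\pi-\theta)+v_-\sin\chi\theta}{\sin\chi\pi}.$$

This function is harmonic on $\mathbb H$ and comparable to $r^\chi$.

**Lemma 11.1.** For $g\in\mathbb H$ and $z=E+\mathrm i\delta$,

$$\frac\alpha2\int_{\mathbb R}|h|^{s-\alpha-1}\,\mathbb E\,\phi\Big(\frac{-1}{X_z+h^2g}\Big)dh\le e^{-3\varpi}\phi(g)|g|^{-s}.$$

*Proof.* For real $g\ne0$, this is (4.1) with $F(u)=u^{s/2}$. The left side is harmonic in $g$, continuous up to $\mathbb R\setminus\{0\}$, and homogeneous of degree $-\omega$, where $\omega=(s-\alpha)/2<\chi$. Its angular profile is therefore at most $e^{-3\varpi}$ times that of $\phi$ with $\chi$ replaced by $\omega$. Finally, $\sin(\omega\theta)/\sin(\omega\pi)$ increases with $\omega\in(0,1)$, because $x\cot x$ decreases on $(0,\pi)$. ∎

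### 11.2. Typical Environments

For a set $\Omega$ of sites, let $G^\Omega$ be the resolvent at $E+\mathrm i\eta$ of $H$ restricted to the complement of $\Omega$, extended by zero.

**Definition 11.2.** The set $\Omega$ is *$\varepsilon$-typical* if the following hold whenever $h$ is an independent copy of a row of $T$.

1. For all $t\in[0,1/\varepsilon]$, we have $\big|\mathbb E_he^{\mathrm ith^{\mathsf T}G^\Omega h}-\exp(-\Gamma(1-\frac\alpha2)t^{\alpha/2}y(E+\mathrm i\delta))\big|\le\varepsilon$.
2. For all $u\notin\Omega$, we have $\mathbb P_h\big(|h^{\mathsf T}(G^\Omega-G^{\Omega\cup\{u\}})h|>\varepsilon\big)\le\varepsilon$.

**Lemma 11.3.** Let $x\in\Omega$ and $u\notin\Omega$. Write $g_x=G^{\Omega\setminus\{x\}}_{xx}$ and $g_u=G^\Omega_{uu}$.

1. For $t\in\{s,\chi\}$, integrating only $T_{xu}$ and $V_x$, we have $N_*\mathbb E\big[|T_{xu}|^s|g_x|^t\big]\le C\phi(g_u)|g_u|^{-s}$.
2. Suppose $\varepsilon$ is small, $N$ is large, and $\Omega$ is $\varepsilon$-typical. Integrating the row of $x$ and $V_x$, we have $N_*\mathbb E\big[|T_{xu}|^s\phi(g_x)\big]\le e^{-2\varpi}\phi(g_u)|g_u|^{-s}$.

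*Proof.* Let $h$ be the row of $x$, and set $v=|g_u|^{1/2}h_u$. By (F1), integrating $V_x$ replaces $g_x$ by $-1/Q(v)$, where $Q(v)=E+\mathrm i\eta+\mathrm i\delta+h^{\mathsf T}G^\Omega h$. The replacement is exact for $\phi(g_x)$, and costs a constant for $|g_x|^t$.

The function $Q$ is quadratic in $v$, with leading coefficient of modulus one and $|Q|\ge\delta$ on $\mathbb R$. So $|Q(v)|\ge\max(\delta,\min_i|v-\operatorname{Re}v_i|^2)$, where $v_1,v_2$ are its roots. It follows that $\int|v|^{s-\alpha-1}|Q(v)|^{-t}dv\le C$. The contributions of small and of large $|v|$ are small, uniformly in $Q$. The density of $h_u$ is at most $CN_*^{-1}|h_u|^{-1-\alpha}$, which gives (1).

For (2), we may restrict $|v|$ to a compact subset of $(0,\infty)$. Since $|g_u|\le N^{3/2}$, the density of $h_u$ there is $(\frac\alpha2+o(1))N_*^{-1}|h_u|^{-1-\alpha}$. Schur's formula gives

$$h^{\mathsf T}G^\Omega h=h^{\mathsf T}G^{\Omega\cup\{u\}}h+\frac{g_u}{|g_u|}(v+v_0)^2,$$

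where $v_0$ does not depend on $h_u$. By condition (2), $v_0$ is small in probability, and the first term on the right approximately satisfies condition (1).

The function $\phi(-1/w)$ is the real part of a constant multiple of $\int_0^\infty t^{\chi-1}e^{\mathrm itw}dt$, and here $\operatorname{Im}w\ge\delta$. So as $\varepsilon\to0$ and $N\to\infty$, the integrand converges uniformly to that of Lemma 11.1. ∎

## 12. Decay of the Resolvent

We prove a moment bound in Section 12.1, use it to propagate typicality in Section 12.2, and pass to infinite volume in Section 12.3.

An event is *overwhelming* if, for every $B$, its complement has probability at most $\exp(-(\log N)^B)$ for large $N$. Let $\mathcal T(\eta)$ be the following statement: for all $\varepsilon$ and $B$, overwhelmingly, every $\Omega$ with $|\Omega|\le(\log N)^B$ is $\varepsilon$-typical.

### 12.1. Path Expansion

Let $\gamma=(x_0,\dots,x_m)$ be a self-avoiding path outside $\Omega$, with $m\le k$. Write $g_i=|G^{\Omega\cup\{x_0,\dots,x_{i-1}\}}_{x_ix_i}|$, and define

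$$w^\Omega(\gamma)=e^{\varpi m}(g_m^s+g_m^{s/2})\prod_{i<m}g_i^s|T_{x_ix_{i+1}}|^s,\qquad Z_x^\Omega=\sum_{\gamma:\ x_0=x}w^\Omega(\gamma).$$

Iterate the identity $G^\Omega_{xy}=-G^\Omega_{xx}\sum_uT_{xu}G^{\Omega\cup\{x\}}_{uy}$, valid for $x\ne y$, at most $k$ times. Bound the remainder using $|G_{uy}|^2\le|G_{uu}|/\eta$. For large $N$,

$$\sum_y|G^\Omega_{xy}|^s\le Z_x^\Omega,\qquad|G^\Omega_{xy}|^s\le\eta^{-1}e^{-\varpi k}Z^\Omega_x\quad\text{if }|x-y|\ge k.\tag{12.1}$$

Restrict to the event that all removed sets that occur are typical, and integrate the rows of $x_0,x_1,\dots$ in order. Typicality of a set does not depend on its own rows. So we may use Lemma 11.3(1) at the first vertex, Lemma 11.3(2) at the interior vertices, and (F2) at the last. This gives

$$\mathbb E[Z_x^\Omega;\ \text{typicality}]\le C.\tag{12.2}$$

**Lemma 12.1.** Suppose $\mathcal T(\eta)$ holds and $\eta\ge1/N$. Then for all $\varepsilon$ and $B$, overwhelmingly, every $\Omega_0$ with $|\Omega_0|\le(\log N)^B$ satisfies

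$$F:=N^{-1}\sum_{x,y}|G^{\Omega_0}_{xy}|^s\le N^\varepsilon.$$

*Proof.* For $\Omega\supset\Omega_0$, Schur's formula gives

$$G^{\Omega_0}=G^\Omega+\sum_{v,v'\in\Omega\setminus\Omega_0}a_vG^{\Omega_0}_{vv'}a_{v'}^{\mathsf T},\qquad a_v=\delta_v-G^\Omega T\delta_v.$$

Since $\eta^{-s}\le N$, (12.1) yields

$$F\le N^{-1}\sum_uZ^\Omega_u+\Big(|\Omega|+\sum_{v\in\Omega\setminus\Omega_0}\sum_{u\notin\Omega}|T_{vu}|^sZ_u^\Omega\Big)^2.$$

Set $\omega(t)=\min(|t|^s,|t|^{\alpha/2})$, so that $\mathbb E\omega(T_{vu})\le C/N$, and define

$$\mathsf W(\Omega)=\sum_{u\notin\Omega}\Big(N^{-1}+\sum_{v\in\Omega\setminus\Omega_0}\omega(T_{vu})\Big)(1+Z^\Omega_u).$$

Because $|t|^s\le\omega(t)(1+\omega(t))^{2/\alpha}$, we have $F\le(2+|\Omega|+\mathsf W(\Omega))^C$. So if $F>N^\varepsilon$, then $\mathsf W(\Omega)\ge N^{c\varepsilon}$ for *every* $\Omega\supset\Omega_0$ of polylogarithmic size.

Each term in the expansion of $\mathsf W(\Omega)$ specifies a path starting at $u$; the summand $1$ specifies the single site $u$. Add that path to $\Omega$ and repeat, $q$ times in all, starting from $\Omega_0$. Let $\mathsf W_q$ be the sum, over all such sequences, of the product of the $q$ terms. If $F>N^\varepsilon$ and $q$ is polylogarithmic, then $\mathsf W_q\ge N^{c\varepsilon q}$.

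On the other hand, integrate the rows in the order in which they were added. At most $3q$ vertices begin a path, end a path, or carry a factor $\omega$. At these we use Lemma 11.3(1) or (F2), conditionally on the entries appearing in $\omega$, and then integrate those entries. At all other vertices we use Lemma 11.3(2). This gives

$$\mathbb E[\mathsf W_q;\ \text{typicality}]\le\big(C(L^d+qk)\big)^q.$$

Take $q$ to be a large power of $\log N$. Markov's inequality and a union bound over $\Omega_0$ finish the proof. ∎

### 12.2. Typicality Below the Level Spacing

**Lemma 12.2.** The statement $\mathcal T(N^{-3/2})$ holds.

*Proof.* We start at $\eta=N^{-1/10}$. By (F1) and (F4), $\mathbb E(-\mathrm iG_{vv})^{\alpha/2}\to y(E+\mathrm i\delta)$. Approximate this power uniformly by a Lipschitz function. By (F3), one row changes its average over a block by at most $C/(N\eta)$. McDiarmid's inequality shows that, overwhelmingly, all block averages of $(-\mathrm iG_{vv})^{\alpha/2}$ are $y(E+\mathrm i\delta)+o(1)$. By (F3) again, the same holds for every $G^\Omega$ with $|\Omega|$ polylogarithmic.

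The off-diagonal part of $h^{\mathsf T}G^\Omega h$ tends to zero in probability. Indeed, after truncating $h$ at $N^{1/100}$, its variance is at most $CN^{-1+1/25}\eta^{-2}$. For the diagonal part, we use

$$\mathbb Ee^{-wh_v^2}=1-N_*^{-1}\Gamma(1-\tfrac\alpha2)w^{\alpha/2}(1+o(1))\qquad\text{for }\operatorname{Re}w\ge0,\ |w|\le N.$$

This gives condition (1). The form in condition (2) equals $(h\cdot a)^2$ for a vector with $\|a\|^2\le1/\eta$, by the Ward identity. Since $h$ is stable, $h\cdot a$ has scale at most $C(N\eta)^{-1/2}$. So $\mathcal T(N^{-1/10})$ holds.

Next suppose $\mathcal T(\eta)$ holds with $\eta\ge1/N$, and let $\eta'\in[\eta^{3/2},\eta]$. Set $\zeta_v=\|G^\Omega(\eta)\delta_v\|$. The resolvent identity and the spectral theorem give

$$|G^\Omega_{vv'}(\eta')-G^\Omega_{vv'}(\eta)|\le\frac{\eta^2}{\eta'}\zeta_v\zeta_{v'}\le N^{-1/20}\zeta_v\zeta_{v'}.$$

By Lemma 12.1, $\sum_v\zeta_v^s\le N^{1+\varepsilon}$. Hence $\mathbb P_h(\sum_v|h_v|\zeta_v>t)\le Ct^{-\alpha}(L^d+N^\varepsilon)$. For small $\varepsilon$, every form $h^{\mathsf T}G^\Omega h$ therefore changes by $o(1)$ in probability. So $\mathcal T(\eta')$ holds. Finitely many such steps reach $\eta=1/N$, and one more reaches $N^{-3/2}$. ∎

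### 12.3. Proof of Proposition 3.2

Let $z_0=E+\mathrm iN^{-3/2}$, and let $z$ have real part $E$ and $0<\operatorname{Im}z\le N^{-3/2}$. Write $G_{\mathbb T}$ for the resolvent on the torus.

*Step 1: decay on the torus.* By (12.1), (12.2), and Lemma 12.2, with probability at least $1-e^{-ck}$, all entries of $G_{\mathbb T}(z_0)$ at distance at least $k$ are at most $e^{-ck}$. By (F2), the spectrum is at distance at least $N^{-5/4}$ from $E$, except with probability $CL^dN^{-1/4}$. On these events, truncate the series $G_{\mathbb T}(z)=\sum_i(z-z_0)^iG_{\mathbb T}(z_0)^{i+1}$ after $k$ terms. With probability at least $1-N^{-1/5}$, we obtain

$$|G_{\mathbb T}(z)_{xy}|\le e^{-ck}\qquad\text{whenever }|x-y|>k^2.\tag{12.3}$$

*Step 2: a geometric resolvent inequality.* Now let $G=(H-z)^{-1}$ on $\mathbb Z^d$. Fix a site $y$, and let $j$ be a block with $|j-y|>4k^2$. Let $\mathcal B$ be the cube of radius $3k^2$ about $j$, and let $\partial$ be its outer boundary layer. Build a torus operator that agrees with $H$ in $\mathcal B$ and uses independent variables elsewhere. Let $\mathbf 1'$ be the indicator of the cube of radius $2k^2$ about $j$. Two resolvent identities give

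$$\|\mathbf 1_jG\delta_y\|\le\|\mathbf 1_jG_{\mathbb T}[T,\mathbf 1']\|\cdot\|\mathbf 1_{\mathcal B}G\mathbf 1_{\mathcal B}\|\cdot\|\mathbf 1_{\mathcal B}T\mathbf 1_\partial\|\cdot\|\mathbf 1_\partial G^{\mathcal B}\delta_y\|.$$

Condition on the data outside $\mathcal B$, which determine the last factor. Each matrix in the other factors has at most $N^C$ entries. Every entry has a bounded conditional moment of a fixed small order, by (F2) or by the tail of $T$. So for small $t$, each of these matrix norms has $4t$-th moment at most $N^{Ct}$. Hölder's inequality and (12.3) give

$$\mathbb E\|\mathbf 1_jG\delta_y\|^t\le N^{-1/50+Ct}\,\mathbb E\|\mathbf 1_\partial G^{\mathcal B}\delta_y\|^t.\tag{12.4}$$

*Step 3: restoring $\mathcal B$.* Let $\psi_i$ range over the entries of $G\delta_y$ within distance one of $\partial$. Let $\xi$ range over $1$, the entries of $\mathbf 1_\partial G^{\mathcal B}\mathbf 1_\partial$, and the entries of $\mathbf 1_{\mathcal B}T\mathbf 1_\partial$. The resolvent identity gives

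$$\|\mathbf 1_\partial G^{\mathcal B}\delta_y\|\le N^C\max|\xi|^2\max_i|\psi_i|.$$

We claim that for a fixed small $t_1$ and all $t\le t_1$,

$$\mathbb E\big[|\xi|^{t_1}|\psi_i|^t\big]\le C_t\,\mathbb E|\psi_i|^t.\tag{12.5}$$

If $X$ is Cauchy or symmetric stable, then $\mathbb E|X-a|^{\pm u}\le C(1+|a|)^{\pm u}$ for small $u>0$ and all $a\in\mathbb C$. Factor a rational function $f$ of degree at most two, and apply Hölder's inequality to $f$ and to $1/f$. This gives $(\mathbb E|f(X)|^{2t})^{1/2}\le C_t\mathbb E|f(X)|^t$. By Minkowski's inequality, the bound extends to functions of two independent variables that are of this form in each.

If $\xi=G^{\mathcal B}_{vv'}$, integrate $V_v$ and $V_{v'}$. If $\xi$ is an entry of $T$, integrate that entry. In both cases $\psi_i$ has the required form, and Cauchy–Schwarz gives (12.5).

Now split according to whether $\max|\xi|\le N^{C'}$. For a large constant $C'$ and $t\le t_1/4$, (12.5) and a union bound control the part where this fails. We get

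$$\mathbb E\|\mathbf 1_\partial G^{\mathcal B}\delta_y\|^t\le N^{Ct}\,\mathbb E\max_i|\psi_i|^t.$$

Fix $t$ small, take $N$ large, and set $g(j)=\mathbb E\|\mathbf 1_jG\delta_y\|^t$. Together with (12.4), this shows

$$g(j)\le\frac12\max_{|j'-j|\le4k^2}g(j')\qquad\text{whenever }|j-y|>4k^2.$$

By (F2), $g\le C_N$ uniformly in $z$. Iterating proves the proposition. ∎
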